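\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
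\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{Bounded Periodic Orbits over a Fixed Number Field,\\ and the Additive Energy of $\SL_2(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
McMullen conjectured that an irreducible matrix $U\in\GL_n(\Z)$ of infinite order has periodic points of arbitrarily large period in some compact invariant set of lattices, and he proved this when $U$ is conjugate to its inverse. The statement underlies the $\GL_n$ form of his Arithmetic Chaos Conjecture. We prove it, in every dimension, whenever $\Q(U)$ is Galois over $\Q$, and more generally whenever $\Q(U)$ is cyclic or dihedral over a proper subfield. A single compact set serves for all non-degenerate units of the field. The key ingredient is an isospectral identity for the Cayley transform of a cyclic shift. We also prove the conjecture of Bourgain and Kontorovich that the ball of radius $N$ in $\SL_2(\Z)$ has additive energy $O(N^{4+\vep})$.
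\end{abstract}

\section{Introduction}

We treat two conjectures that appear in the work of Bourgain and Kontorovich \cite{BK18} on traces of thin semigroups. The first concerns bounded closed orbits defined over a prescribed number field, see Conjecture \ref{conj:McM}, and we prove it for a large class of fields of every degree. The second concerns additive energy, see Conjecture \ref{conj:En}, and we prove it in full.

\subsection{Low-Lying Closed Geodesics Over a Fixed Field}

Fix a real quadratic field $K$. A long closed geodesic on the modular surface usually travels far into the cusp. Nevertheless, infinitely many of those defined over $K$ remain in one compact set. This is shown by the explicit periodic continued fractions of \cite{Woo78,Wil80,McM09,Mer13}; for recent refinements, see \cite{KKOS26}. McMullen's Arithmetic Chaos Conjecture \cite{McM12} predicts that their number grows exponentially with the period, and that the compact set need not depend on $K$.

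Mercat \cite{Mer13} related this problem to Zaremba's Conjecture, proofs of which have been announced by Shkredov \cite{Shk26} and Zhang \cite{Zha26}. Those preprints concern dimension two, and we make no use of them.

\subsection{Higher Dimensions}

Let
$$
\cX_n=\PGL_n(\R)/\PGL_n(\Z)
$$
be the space of lattices in $\R^n$ up to scaling. A matrix $U\in\GL_n(\Z)$ acts on $\cX_n$ from the left. We call $U$ {\bf irreducible} if its characteristic polynomial is irreducible over $\Q$. Then $K=\Q(U)$ is a number field of degree $n$, and $U$ is a unit in $K$.

\begin{conj}[{McMullen \cite[Conjecture 1.7]{McM09}}]\label{conj:McM}
Let $U\in\GL_n(\Z)$ be irreducible and of infinite order. Then some compact $U$-invariant subset of $\cX_n$ contains $U$-periodic points of arbitrarily large period.
\end{conj}

For $n=2$ this is the infinitude recalled above. The $\GL_n$ version of Arithmetic Chaos proposed in \cite[\S1.2]{BK18} strengthens it to exponential growth.

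McMullen \cite{McM09} proved Conjecture \ref{conj:McM} when $U$ is conjugate to $U^{-1}$ over $\Q$. This hypothesis forces $n$ to be even and the eigenvalues of $U$ to come in reciprocal pairs. It reflects a feature of the two-dimensional constructions, in which the orbit follows a closed geodesic forwards and then backwards. For a general unit there is no such reversal.

\subsection{Additive Energy}

Write $\cS_N=\{\gamma\in\SL_2(\Z):\|\gamma\|<N\}$, and let
$$
E(\cS_N)=\#\{(\gamma_1,\gamma_2,\gamma_3,\gamma_4)\in\cS_N^4:\gamma_1+\gamma_2=\gamma_3+\gamma_4\}.
$$
As $|\cS_N|\asymp N^2$, the diagonal solutions give $E(\cS_N)\gg N^4$.

\begin{conj}[{Bourgain--Kontorovich \cite[\S6]{BK18}}]\label{conj:En}
For every $\vep>0$, we have $E(\cS_N)\ll N^{4+\vep}$.
\end{conj}

Using $\ell^2$-decoupling, they showed that for small $\kappa>0$ one can delete fewer than $N^{2-\kappa}$ elements of $\cS_N$ so that the rest has energy $\ll N^{4+2\kappa+\vep}$. This is the key input for their exponent of distribution $1/3-\vep$. They also explain why their argument cannot do without the deletion.

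\subsection{Statements of the Main Theorems}

\begin{Def}\label{def:dih}
A number field $K$ is of {\bf dihedral type} if it has a subfield $F$, with $d=[K:F]$ prime, such that the $F$-embeddings of $K$ into $\overline\Q$ can be labelled by $i\in\Z/d$ in such a way that every element of $\Gal(\overline\Q/F)$ permutes them by a map $i\mapsto\pm i+b$.
\end{Def}

\begin{thm}\label{thm:main}
Let $n\ge2$, and let $U\in\GL_n(\Z)$ be irreducible and of infinite order. If $\Q(U)$ is of dihedral type, then Conjecture \ref{conj:McM} holds for $U$.
\end{thm}

The hypothesis concerns only the field. No relation among the eigenvalues of $U$ is needed. If $K$ has a nontrivial automorphism, then it has one of prime order, whose fixed field may be taken as $F$. Also, every permutation of $\Z/3$ has the form $i\mapsto\pm i+b$. This gives the following

\begin{cor}\label{cor:main}
Conjecture \ref{conj:McM} holds for $U$ whenever $\Q(U)$ has a nontrivial automorphism or is cubic over a subfield. In particular, it holds, in every dimension, whenever $\Q(U)/\Q$ is Galois.
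\end{cor}

McMullen's theorem is the case in which $U\mapsto U^{-1}$ is an automorphism.

The main case of Theorem \ref{thm:main} holds uniformly in the unit. Let $\cX_K$ be the space of lattices in $K_\R=K\otimes\R$ up to scaling; the units of $K$ act on it by multiplication. Call a unit $u$ {\bf non-degenerate} if the ratio of its images under two distinct embeddings of $K$ is never a root of unity.

\begin{thm}\label{thm:unif}
Let $K$ be of dihedral type. There is a compact set $\mathcal K\subset\cX_K$, depending only on $K$, which for every non-degenerate unit $u$ contains entire $u$-periodic orbits of arbitrarily large period.
\end{thm}

\begin{rmk}
These theorems fall short of Arithmetic Chaos. We obtain infinitely many bounded periodic orbits, not exponentially many, and $\mathcal K$ depends on $K$. Conjecture \ref{conj:McM} itself remains open in general. The first fields not covered are the quartic fields with Galois group $A_4$ or $S_4$.
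\end{rmk}

Our second result needs no such qualification.

\begin{thm}\label{thm:En}
Conjecture \ref{conj:En} is true. That is, $E(\cS_N)\ll N^{4+\vep}$ for every $\vep>0$.
\end{thm}

By Cauchy--Schwarz, the sumset $\cS_N+\cS_N$ therefore has $\gg N^{4-\vep}$ elements, out of $O(N^4)$ possible. It also follows that the sieve of \cite{BK18} needs neither decoupling nor the deletion of an exceptional set.

\subsection{Organization}

In \S\ref{sec:ingr} we set up coordinates, outline the arguments, and state the two results that we quote. The isospectral identity is proved in \S\ref{sec:id}, and \S\ref{sec:constr} turns it into bounded periodic orbits. We bound their periods from below in \S\ref{sec:proof}, which completes the proofs of Theorems \ref{thm:unif} and \ref{thm:main}. Theorem \ref{thm:En} is proved in \S\ref{sec:En}, which is independent of \S\S\ref{sec:id}--\ref{sec:proof}.

\subsection{Notation}

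We write $f\ll g$ or $f=O(g)$ for $|f|\le Cg$, and $f\asymp g$ for $f\ll g\ll f$. The exponent $\vep>0$ is arbitrarily small and may change from line to line; implied constants may depend on it. In \S\ref{sec:constr} they depend only on $K$ and on the choices made in \S\ref{sec:id}. The norm $\|\cdot\|$ of a matrix is its largest entry in absolute value. The ring of integers of $K$ is $\cO$.

\section{Coordinates and Ingredients}\label{sec:ingr}

\subsection{Coordinates}

Let $\Sigma$ be the set of the $n$ embeddings of $K$ into $\overline\Q\subset\C$. For $y\in K$ and $a\in\Sigma$, write $y_a$ for the image of $y$. We identify $K\otimes\C$ with $\C^\Sigma$, so that multiplication by $y$ is the matrix $\diag(y_a)$. The subspace $K_\R$ is the fixed set of the conjugation $\iota$ given by $(\iota v)_a=\overline{v_{\bar a}}$.

A subfield $F$ divides $\Sigma$ into {\bf blocks}, according to the restriction of an embedding to $F$. The matrix of an $F$-linear map of $K$ is block diagonal, and its blocks are Galois conjugates of one another. Fix an embedding of $F$ and consider the corresponding block. By Galois descent, a matrix $C$ over $\overline\Q$ indexed by this block comes from an $F$-linear map of $K$ if and only if
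\begin{equation}\label{eq:desc}
g(C_{ij})=C_{g(i),g(j)}\qquad\text{for all } g\in\Gal(\overline\Q/F).
\end{equation}

If $U$ is irreducible and $K=\Q(U)$, there is an isomorphism $\Q^n\cong K$ which carries $U$ to multiplication by a unit $u$. It identifies $\cX_n$ with $\cX_K$. Since $u$ preserves covolume, the class of a lattice $\Lambda$ is fixed by $u^\ell$ exactly when $u^\ell\Lambda=\Lambda$.

\subsection{The Main Ideas}

This subsection is only an outline. Let $C_1,C_2$ be fixed rational linear maps of $K$ in general position, and let $y=u^m$ with $m$ large. The closed orbit attached to the word
$$
\gamma=C_1\,y\,C_2\,y
$$
shadows a closed orbit of $u$ twice, with two jumps of bounded size, and so it stays in a compact set. The difficulty is that the eigenvalues of $\gamma$ normally generate a new field for each $m$.

We look for $C_1,C_2$ such that $\gamma$ has the same eigenvalues as $y^2$ for \emph{every} $y$. For large $n$ this imposes far more equations than there are unknowns, but it can be solved. For example, if $K/\Q$ is cyclic of odd degree with generator $\sigma$, one may take
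$$
C_1=(1+2\sigma)(1-2\sigma)^{-1},\qquad C_2=C_1^{-1}.
$$
The solution uses a cyclic ordering of the embeddings. It descends to $F$ when the Galois group preserves this ordering up to reversal, which is the reason for Definition \ref{def:dih}. The use of a trace identity for a word with long periodic stretches goes back, for $2\times2$ matrices, to \cite{Wil80,McM09,Mer13}.

For Theorem \ref{thm:En}, an additive quadruple gives three vectors that are orthogonal for the form $\det$, and we sort such triples by their Gram matrix. Bourgain and Demeter \cite{BD15} used Gram matrices and Siegel's mass formula in this way for lattice points on a sphere in $\Z^4$. Our form is indefinite, so each Gram matrix carries infinite orbits of $\SL_2(\Z)\times\SL_2(\Z)$. The additional task is to count the points of such an orbit in a box, uniformly in the orbit.

\subsection{Two Quoted Results}

\begin{thm}[Skolem--Mahler--Lech \cite{Lec53}]\label{thm:SML}
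Let $c_j\in\C$ and $\mu_j\in\C^\times$ be finitely many numbers. If $\sum_jc_j\mu_j^m=0$ for infinitely many $m\ge1$, then this holds for all $m$ in some infinite arithmetic progression.
\end{thm}

The next bound goes back to Venkov and Pall.

\begin{thm}[{\cite[Proposition 3.4]{ELMV12}}]\label{thm:VP}
Let $Q$ be a non-degenerate integral ternary quadratic form, and let $q=A\xi^2+B\xi\eta+C\eta^2$ be a non-degenerate integral binary form. Let $f^2$ be the largest square dividing $\gcd(A,B,C)$. Then the number of $\SO_Q(\Z)$-orbits of isometric embeddings of $(\Z^2,q)$ into $(\Z^3,Q)$ is
$$
\ll_{Q,\vep} f\cdot\max(|A|,|B|,|C|)^\vep.
$$
\end{thm}

\section{The Isospectral Identity}\label{sec:id}

Fix $K$, $F$ and $d$ as in Definition \ref{def:dih}. The goal of this section is the following

\begin{prop}\label{prop:id}
There are invertible $F$-linear maps $C_1,C_2$ of $K$ such that, on each block $I\subset\Sigma$:
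\begin{enumerate}
\item all off-diagonal entries of $C_2$ are non-zero, and
\item for every complex diagonal matrix $D=\diag(x_a)_{a\in I}$,
\begin{equation}\label{eq:id}
\det(\lambda^2-C_1DC_2D)=\prod_{a\in I}(\lambda^2-x_a^2).
\end{equation}
\end{enumerate}
\end{prop}

Both properties are preserved by Galois conjugation, the second because it is a polynomial identity in $\lambda$ and the $x_a$. So it is enough to treat the block labelled by $\Z/d$, and to check \eqref{eq:desc}. We shall use the matrix
\begin{equation}\label{eq:M}
M=\mat{0}{C_1D}{C_2D}{0},
\qquad\text{which has}\qquad
\det(\lambda-M)=\det(\lambda^2-C_1DC_2D).
\end{equation}

\subsection{The Case $d=2$}

Write $K=F(\theta)$ with $\theta^2\in F$, and set
$$
C_1=\mat{1}{1+\theta}{1-\theta}{1},\qquad
C_2=\mat{1}{1+\theta^{-1}}{1-\theta^{-1}}{1}.
$$
These satisfy \eqref{eq:desc}, and (1) holds because $\theta\ne\pm1$. Their determinants are $\theta^2$ and $\theta^{-2}$, so $\det(C_1DC_2D)=x_0^2x_1^2$. The trace of $C_1DC_2D$ is
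$$
x_0^2+x_1^2+x_0x_1\left[(1+\theta)(1-\theta^{-1})+(1-\theta)(1+\theta^{-1})\right]=x_0^2+x_1^2.
$$
This proves \eqref{eq:id}.

\subsection{The Case of Odd $d$}

Each $g\in\Gal(\overline\Q/F)$ acts by $g(i)=\chi(g)i+b(g)$, where $\chi$ is a character with values $\pm1$, possibly trivial. Choose $\theta\in\overline\Q^\times$ with $g(\theta)=\chi(g)\theta$ for all $g$, and put
$$
\alpha=\frac{1+\theta}{1-\theta},\qquad\text{so that}\qquad g(\alpha)=\alpha^{\chi(g)}.
$$
After multiplying $\theta$ by a suitable rational number, we may assume that $\theta\ne\pm1$ and $\alpha^{2d}\ne1$.

Let $S$ be the matrix with $S_{i,i+1}=\alpha$ for $i\in\Z/d$, and all other entries zero. As $d$ is odd, $\det(1\pm S)=1\pm\alpha^d\ne0$. Define
$$
C_1=\theta\,(1+S)(1-S)^{-1},\qquad C_2=C_1^{-1}.
$$

We first check \eqref{eq:desc}. The rule $(g\cdot C)_{g(i),g(j)}=g(C_{ij})$ defines a semilinear ring automorphism, and $g\cdot S=S^{\chi(g)}$. Replacing $S$ by $S^{-1}$ changes the sign of $(1+S)(1-S)^{-1}$, and the factor $\theta$ compensates for this. Hence $g\cdot C_1=C_1$, and so $g\cdot C_2=C_2$.

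Property (1) follows from
$$
\theta C_2=2(1+S)^{-1}-1,\qquad
(1+S)^{-1}=\frac{1-S+S^2-\dots+S^{d-1}}{1+\alpha^d}.
$$

It remains to prove \eqref{eq:id}. The scalar $\theta$ cancels from $C_1DC_2D$, so we may omit it in \eqref{eq:M}. Multiplying $\lambda-M$ on the left by $\diag(1-S,\,1+S)$, which has determinant $1-\alpha^{2d}$, gives
$$
\mat{\lambda(1-S)}{-(1+S)D}{-(1-S)D}{\lambda(1+S)}
=\mat{\lambda}{-D}{-D}{\lambda}+\mat S00S\mat{-\lambda}{-D}{D}{\lambda}.
$$
Conjugation by $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ turns this into
$$
\mat{\lambda-D}{-S(\lambda-D)}{-S(\lambda+D)}{\lambda+D}
=\mat{1}{-SY^{-1}}{-SY}{1}\mat{\lambda-D}00{\lambda+D},
$$
where $Y=(\lambda+D)(\lambda-D)^{-1}=\diag(Y_i)$. Taking determinants, we find
\begin{equation}\label{eq:detY}
(1-\alpha^{2d})\det(\lambda-M)=\det(1-SYSY^{-1})\prod_i(\lambda^2-x_i^2).
\end{equation}

The only non-zero entries of $SYSY^{-1}$ are $\alpha^2Y_{i+1}/Y_{i+2}$, in position $(i,i+2)$. Since $d$ is odd, the map $i\mapsto i+2$ is a single $d$-cycle. The product of the entries along this cycle telescopes to $\alpha^{2d}$. Therefore
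$$
\det(1-SYSY^{-1})=1-\alpha^{2d},
$$
whatever the value of $Y$. Inserting this into \eqref{eq:detY} gives \eqref{eq:id}, and completes the proof of Proposition \ref{prop:id}. \qed

\section{Construction of the Periodic Orbits}\label{sec:constr}

From now on $C_1,C_2$ are the full $n\times n$ matrices of Proposition \ref{prop:id}. Say that $y\in K^\times$ is {\bf separated} if
\begin{equation}\label{eq:sep}
|y_a^2-y_b^2|\ \ge\ n^{-2}\max(|y_a|,|y_b|)^2\qquad\text{for all } a\ne b\in\Sigma.
\end{equation}

\subsection{Bounded Intertwiners}

\begin{lem}\label{lem:R}
Let $y$ be separated. There are block diagonal $R_1,R_2\in\GL(K_\R)$ with
\begin{equation}\label{eq:R}
R_1C_1y=yR_2,\qquad R_2C_2y=yR_1,
\end{equation}
and $\|R_s\|,\|R_s^{-1}\|\ll1$ for $s=1,2$. The implied constant does not depend on $y$.
\end{lem}

\begin{proof}
Let $M$ be the $2n\times2n$ matrix \eqref{eq:M} with $D=\diag(y_a)$. By \eqref{eq:id} and \eqref{eq:sep}, it has the $2n$ distinct eigenvalues $\pm y_a$. Let $\Pi_a$ be the spectral projection belonging to $y_a$. We claim that
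\begin{equation}\label{eq:Pi}
\|\Pi_a\|\ll1.
\end{equation}

Put $z_b=y_b/\lambda$. Each column of $1-M/\lambda$ is an affine function of a single variable $z_b$, and each $z_b$ occurs in two columns. So the adjugate $A(z)$ of $1-M/\lambda$ is a fixed matrix of polynomials of degree at most $2$ in each $z_b$. The determinant is $\prod_b(1-z_b^2)$. Hence
$$
\Pi_a=\lim_{\lambda\to y_a}(1-z_a)(1-M/\lambda)^{-1}
=\frac{A(z)}{2\prod_{b\ne a}(1-z_b^2)},\qquad z_b=y_b/y_a.
$$
The numerator is $\ll\prod_b\max(1,|z_b|)^2$, while \eqref{eq:sep} gives $|1-z_b^2|\gg\max(1,|z_b|)^2$ for $b\ne a$. This proves \eqref{eq:Pi}.

Write $\Pi_a=v^{(a)}r^{(a)}$, where $r^{(a)}=(r_1^{(a)},r_2^{(a)})$ is a left eigenvector of Euclidean length one and $v^{(a)}=(v_1^{(a)},v_2^{(a)})$ is a right eigenvector. Then $v^{(a)}$ is bounded, by \eqref{eq:Pi}. Let $R_s$ be the matrix with rows $r_s^{(a)}$, and let $V_s$ be the matrix with columns $v_s^{(a)}$. The equations $r^{(a)}M=y_ar^{(a)}$ are exactly \eqref{eq:R}. Since \eqref{eq:id} holds block by block, $r^{(a)}$ is supported on the block of $a$. So $R_1$ and $R_2$ are block diagonal.

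The matrix $\diag(1,-1)$ anticommutes with $M$, so $(v_1^{(a)},-v_2^{(a)})$ is an eigenvector for $-y_a$. Biorthogonality of left and right eigenvectors now reads
$$
R_1V_1+R_2V_2=1,\qquad R_1V_1-R_2V_2=0.
$$
Thus $R_s^{-1}=2V_s$, which is bounded.

Finally, $M$ commutes with the conjugation $\iota$. So $v\mapsto\overline{r^{(a)}(\iota v)}$ is a left eigenvector of length one for $y_{\bar a}$, and we may choose the $r^{(a)}$ so that it equals $r^{(\bar a)}$. (For a real embedding $a$, this fixes the phase of $r^{(a)}$ up to sign.) Then $R_1$ and $R_2$ commute with $\iota$, that is, they preserve $K_\R$.
\end{proof}

\subsection{The Lattices}

Choose an integer $q\ge1$ with $qC_s^{\pm1}\cO\subset\cO$ for $s=1,2$. Let $\cL$ be the set of lattices $\Lambda$ with
$$
q^{2n+1}\cO\subset\Lambda\subset q^{-2n-1}\cO.
$$
This set is finite, and multiplication by any unit permutes it.

Let $u$ be a unit, let $m\ge1$, and suppose that $y=u^m$ is separated. Take $R_1,R_2$ from Lemma \ref{lem:R}, and put $\gamma=C_1yC_2y$. By \eqref{eq:R},
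\begin{equation}\label{eq:conj}
R_1\gamma=y^2R_1.
\end{equation}
So the characteristic polynomial of $\gamma$ has integer coefficients and constant term $\pm1$. It follows that
$$
\Lambda_0=\cO+\gamma\cO+\dots+\gamma^{n-1}\cO
$$
satisfies $\gamma\Lambda_0=\Lambda_0$. Moreover $\cO\subset\Lambda_0\subset q^{-2n}\cO$, so both $\Lambda_0$ and $\Lambda_0'=C_2y\Lambda_0$ belong to $\cL$. We define
\begin{equation}\label{eq:Lam}
\Lambda(u,m)=R_1\Lambda_0.
\end{equation}

\begin{prop}\label{prop:bdd}
The lattice $\Lambda=\Lambda(u,m)$ satisfies $u^{2m}\Lambda=\Lambda$. Its whole $u$-orbit lies in a compact set $\mathcal K\subset\cX_K$ which depends on neither $u$ nor $m$.
\end{prop}

\begin{proof}
The first claim follows from \eqref{eq:conj} and $\gamma\Lambda_0=\Lambda_0$.

For the second, let $0\le j\le m$ and consider $u^jR_su^{-j}$. Its $(a,b)$ entry is $(u_a/u_b)^j(R_s)_{ab}$, whose absolute value is monotone in $j$. At $j=0$ the matrix is $R_s$. At $j=m$ it is
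$$
yR_1y^{-1}=R_2C_2\qquad\text{or}\qquad yR_2y^{-1}=R_1C_1,
$$
by \eqref{eq:R}. All of these are bounded, so $\|u^jR_su^{-j}\|\ll1$ throughout. Also $|\det(u^jR_su^{-j})|=|\det R_s|\gg1$. Hence these matrices lie in a fixed compact set $\cG\subset\GL(K_\R)$.

Now \eqref{eq:R} gives $y\Lambda=R_2\Lambda_0'$. So for $0\le j\le m$ we have
$$
u^j\Lambda=(u^jR_1u^{-j})\,u^j\Lambda_0,\qquad
u^{m+j}\Lambda=(u^jR_2u^{-j})\,u^j\Lambda_0'.
$$
Both $u^j\Lambda_0$ and $u^j\Lambda_0'$ are in $\cL$. We may therefore take $\mathcal K$ to be the image of $\cG\cL$ in $\cX_K$.
\end{proof}

\section{Proof of Theorems \ref{thm:unif} and \ref{thm:main}}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:unif}}

Let $u$ be non-degenerate. We first show that $u^m$ is separated for infinitely many $m$. If $|u_a|\ne|u_b|$, then \eqref{eq:sep} holds for this pair once $m$ is large. If $|u_a|=|u_b|$ with $a\ne b$, then $(u_a/u_b)^{2m}$ is equidistributed on the unit circle. So \eqref{eq:sep} fails for this pair on a set of $m$ of density at most $n^{-2}$. There are fewer than $n^2/2$ pairs, and hence $u^m$ is separated on a set of $m$ of lower density at least $1/2$.

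By Proposition \ref{prop:bdd}, the theorem now reduces to the following

\begin{lem}\label{lem:per}
The $u$-period of $\Lambda(u,m)$ tends to infinity with $m$.
\end{lem}

\begin{proof}
Suppose that the period equals $\ell$ for infinitely many $m$. For these $m$, the map
$$
W=R_1^{-1}u^\ell R_1
$$
preserves $\Lambda_0\in\cL$, and it is bounded independently of $m$. There are only finitely many such maps. Passing to a subsequence, we may assume that $W$ is constant.

The matrix $u^\ell$ has distinct eigenvalues, so $W$ determines $R_1$ up to left multiplication by a diagonal matrix. Let $R$ be one of the matrices $R_1$ in the subsequence. Then \eqref{eq:conj} gives
$$
u^mC_2u^m=C_1^{-1}R^{-1}u^{2m}R
$$
for infinitely many $m$, and all the matrices here are block diagonal. Fix a block $I$ and distinct $a,b\in I$. Comparing $(a,b)$ entries, we get
$$
(C_2)_{ab}\,(u_au_b)^m=\sum_{l\in I}c_l\,u_l^{2m},
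$$
where the $c_l$ do not depend on $m$. By Theorem \ref{thm:SML}, this holds along an arithmetic progression, say of difference $k$. Distinct exponential sequences are linearly independent, and $(C_2)_{ab}\ne0$ by Proposition \ref{prop:id}. Therefore
\begin{equation}\label{eq:mid}
(u_au_b)^k=u_l^{2k}\qquad\text{for some } l\in I.
\end{equation}

Consider the multiplicative group generated by the $u_l$, $l\in I$, modulo torsion. It is free abelian, so it has a translation-invariant total order. The images of the $u_l$ are distinct, because $u$ is non-degenerate. Choose $a,b\in I$ so that $u_a$ and $u_b$ are the two largest. Then \eqref{eq:mid} places $u_l$ strictly between them, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $u\in K$ correspond to $U$. If $u$ is non-degenerate, take the closure of the union of the periodic orbits in Theorem \ref{thm:unif}. This set is compact and $u$-invariant, as required.

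Suppose then that $u$ is degenerate. This case is elementary, and needs no hypothesis on $K$. Some power $w=u^k$ generates a proper subfield $K'$, with ring of integers $\cO'$. Identify $K$ with $(K')^e$, where $e\ge2$. For $\phi\in\End_\R(K'_\R)$, put
$$
\Lambda_\phi=\{(v_1+\phi v_2,\,v_2,\dots,v_e):v_1,\dots,v_e\in\cO'\}.
$$
The map $\phi\mapsto\Lambda_\phi$ gives a continuous injection of the compact torus
$$
\mathbb T=\End_\R(K'_\R)/\End_\Z(\cO')
$$
into $\cX_K$, and $w\Lambda_\phi=\Lambda_{w\phi w^{-1}}$.

As $w$ is a unit of infinite order, Kronecker's theorem shows that two of its conjugates have different absolute values. So conjugation by $w$ is an automorphism of $\mathbb T$ of infinite order. The torsion points of $\mathbb T$ are periodic and dense. Their periods must be unbounded, since otherwise a power of the automorphism would be the identity.

The $u$-period of a point is at least its $w$-period. Hence the compact $u$-invariant set $\bigcup_{0\le j<k}u^j\mathbb T$ contains $u$-periodic points of arbitrarily large period. \qed

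\section{Proof of Theorem \ref{thm:En}}\label{sec:En}

\subsection{Initial Manipulations}

For a $2\times2$ matrix $x$, let $\bar x$ denote its adjugate. Thus
$$
x\bar x=\det x,\qquad \overline{xy}=\bar y\bar x,\qquad
\det(x+y)=\det x+\det y+\tr(\bar xy).
$$
Given a solution of $\gamma_1+\gamma_2=\gamma_3+\gamma_4$ in $\cS_N$, set
$$
x_1=\gamma_1+\gamma_2,\qquad x_2=\gamma_1-\gamma_3,\qquad x_3=\gamma_1-\gamma_4.
$$
The four matrices $x_1\pm x_2\pm x_3$ are the four matrices $2\gamma_i$. So the triple determines the solution, and $\det(x_1\pm x_2\pm x_3)=4$ for all choices of sign. Writing $a_i=\det x_i$, we deduce that
\begin{equation}\label{eq:orth}
\tr(\bar x_ix_j)=0\quad(i\ne j),\qquad a_1+a_2+a_3=4,\qquad \|x_i\|\le2N.
\end{equation}

These conditions are symmetric in the three indices. So $E(\cS_N)\le6|\cT|$, where $\cT$ is the set of triples of integer matrices satisfying \eqref{eq:orth} and
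$$
|a_1|\ge|a_2|\ge|a_3|.
$$
Note that $0<|a_1|\ll N^2$. To a triple in $\cT$ we attach the integer matrices
$$
Y=\bar x_1x_2,\qquad Z=\bar x_1x_3.
$$
They have trace zero and norm $\ll N^2$, and
\begin{equation}\label{eq:YZ}
\det Y=a_1a_2,\qquad \det Z=a_1a_3,\qquad \bar YZ=a_1\bar x_2x_3,\qquad \tr(\bar YZ)=0.
\end{equation}

We will use three elementary facts.
\begin{enumerate}
\item[(F1)] For fixed $k\in\Z$, there are $\ll N^{2+\vep}$ integer matrices of determinant $k$ and norm $\ll N$. This follows from the divisor bound.
\item[(F2)] A centrally symmetric convex planar set of area $A$ contains $\ll1+A/\Delta$ primitive vectors of a lattice of covolume $\Delta$. Indeed, either its lattice points are collinear, or there are $\ll A/\Delta$ of them.
\item[(F3)] A basis of a planar lattice is determined, up to $O(1)$ choices, by its longer vector $v$. Indeed, the other vector has length at most $|v|$ and lies in one of two fixed cosets of $\Z v$.
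\end{enumerate}

\subsection{The Degenerate Triples}

\begin{lem}\label{lem:deg}
The number of triples in $\cT$ with $a_3=0$ is $\ll N^{4+\vep}$.
\end{lem}

\begin{proof}
If $x_3=0$, then $x_1\pm x_2$ both have determinant $4$, and (F1) gives $\ll N^{4+\vep}$ triples. The case $x_2=0$ is the same.

Assume that $x_2,x_3\ne0$. Then $Z$ is non-zero and nilpotent. In a rational basis in which $Z$ is strictly upper triangular, the condition $\tr(\bar YZ)=0$ says that $Y$ is upper triangular. Hence $-\det Y=a_1(a_1-4)$ is a square, say $t^2$. The equation $(a_1-2)^2-t^2=4$ forces $t=0$, so that $a_1=4$ and $a_2=0$. Thus $Y$ is strictly upper triangular too, and is proportional to $Z$.

It follows that $x_2$ and $x_3$ are integer multiples of one primitive matrix $w$, with
$$
\det w=0,\qquad \tr(\bar x_1w)=0,\qquad \|w\|\le2N.
$$
Fix $w$, and choose $g,h\in\SL_2(\Z)$ with $gwh=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Then $gx_1h$ is upper triangular of determinant $4$. So $x_1$ lies in one of $O(1)$ cosets of $\Z w$. Each of $x_1,x_2,x_3$ therefore has $\ll N/\|w\|$ possible values. By (F1), the total is
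$$
\ll\sum_w\frac{N^3}{\|w\|^3}\ll N^3.
$$
This proves the lemma.
\end{proof}

\subsection{Counting in One Orbit}

Now fix ${\bf a}=(a_1,a_2,a_3)$ with $a_3\ne0$. We count the triples first for a given pair $(Y,Z)$, and then for a given conjugacy class of pairs.

\begin{lem}\label{lem:left}
The number of triples in $\cT$ with given ${\bf a}$, $Y$ and $Z$ is $\ll N^2/\|Y\|$.
\end{lem}

\begin{proof}
Consider the $2\times6$ matrix $(x_1\ x_2\ x_3)$, and let $L\subset\Z^6$ be the lattice spanned by its rows. Up to sign, its $2\times2$ minors are the $a_i$ and the entries of $Y$, $Z$ and $\bar x_2x_3$. By \eqref{eq:YZ}, all of them are determined by the data. Hence so is the plane $\Q L$.

The index of $L$ in $\Q L\cap\Z^6$ is the greatest common divisor of the minors, and this divides $a_1+a_2+a_3=4$. So there are $O(1)$ possibilities for $L$.

The covolume of $L$ is the Euclidean length of the vector of minors, which is at least $\|Y\|$. The two rows form a basis of $L$ and have length $\ll N$. By (F2) and (F3), there are $\ll1+N^2/\|Y\|$ such bases. Since $\|Y\|\ll N^2$, the lemma follows.
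\end{proof}

\begin{lem}\label{lem:right}
Let $(Y_0,Z_0)$ come from a triple in $\cT$ with invariants ${\bf a}$, and let $1\le P\ll N^2$. The number of $h\in\SL_2(\Z)$ with $\|h^{-1}Y_0h\|\le P$ and $\|h^{-1}Z_0h\|\ll N^2$ is
$$
\ll\frac{P\log N}{|a_1a_2|^{1/2}}.
$$
\end{lem}

\begin{proof}
We may assume that $P\gg|a_1a_2|^{1/2}$, since otherwise there is no such $h$.

By \eqref{eq:YZ}, the matrices $Y_0$ and $Z_0$ anticommute, and their squares are non-zero scalars. So $1,Y_0,Z_0,Y_0Z_0$ is a basis of $M_2(\Q)$. It consists of integer matrices of norm $N^{O(1)}$, and so does its conjugate by $h$. By Cramer's rule, conjugation by $h$ has norm $N^{O(1)}$ as an operator. Hence $\|h\|\le N^{O(1)}$.

The binary quadratic form $\varphi(v)=\det(v,Y_0v)$ has discriminant $-4a_1a_2$. Its values at the two columns of $h$ are, up to sign, entries of $h^{-1}Y_0h$. By (F3), it is enough to count the primitive $v\in\Z^2$ with
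$$
|\varphi(v)|\le P,\qquad |v|\le N^{O(1)}.
$$

If $\varphi$ is definite, these lie in an ellipse of area $\ll P/|a_1a_2|^{1/2}$, and (F2) applies.

If $\varphi$ is indefinite, write $\varphi=L_1L_2$ with real linear forms of equal norm. Their determinant is $\pm2|a_1a_2|^{1/2}$, and in our region $|L_1(v)|,|L_2(v)|\le T$ for some $T=N^{O(1)}$. Define $j\in\Z$ by
$$
2^{j-1}<\max(|L_1(v)|,P/T)\le2^j.
$$
Then $v$ lies in the parallelogram
$$
|L_1(v)|\le2^j,\qquad |L_2(v)|\le2^{1-j}P.
$$
There are $O(\log N)$ values of $j$, and each parallelogram has area $\ll P/|a_1a_2|^{1/2}$. Applying (F2) to each of them completes the proof.
\end{proof}

Combining the two lemmas and summing over dyadic ranges of $\|Y\|$, we obtain the following

\begin{cor}\label{cor:orbit}
The number of triples in $\cT$ with given ${\bf a}$, and with $(Y,Z)$ in a given orbit of $\SL_2(\Z)$ acting by simultaneous conjugation, is
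$$
\ll\frac{N^2(\log N)^2}{|a_1a_2|^{1/2}}.
$$
\end{cor}

\subsection{Summing Over the Orbits}

Let $V$ be the lattice of integer matrices of trace zero, equipped with the non-degenerate ternary form $\det$. Its rational special orthogonal group is $\PGL_2(\Q)$, acting by conjugation. Since $V$ generates $M_2(\Z)$ as a ring, the stabilizer of $V$ is $\PGL_2(\Z)$. The image of $\SL_2(\Z)$ has index two in this group.

By \eqref{eq:YZ}, the pair $(Y,Z)$ is an isometric embedding into $V$ of the form $a_1a_2\xi^2+a_1a_3\eta^2$. So Theorem \ref{thm:VP} shows that, for given ${\bf a}$, there are $\ll N^\vep f({\bf a})$ orbits. Here $f({\bf a})^2$ is the largest square dividing $a_1\gcd(a_2,a_3)$.

Let $s(a_1)^2$ be the largest square dividing $a_1$. Comparing valuations at each prime gives
$$
f({\bf a})\le s(a_1)\gcd(a_2,a_3).
$$
Fix $a_1$. Then $a_2$ determines $a_3$, and $\gcd(a_2,a_3)=\gcd(a_2,4-a_1)$. For $a_1\ne4$ we have
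$$
\sum_{0<|a_2|\le|a_1|}\gcd(a_2,4-a_1)\le\sum_{g\mid 4-a_1}g\cdot\frac{2|a_1|}g\ll|a_1|^{1+\vep},
$$
and for $a_1=4$ the sum is $O(1)$. Also $|a_1|\le4+2|a_2|\le6|a_2|$, so that $|a_1a_2|^{1/2}\gg|a_1|$.

By Corollary \ref{cor:orbit}, the number of triples in $\cT$ with $a_3\ne0$ is therefore
$$
\ll N^{2+\vep}\sum_{\bf a}\frac{f({\bf a})}{|a_1|}
\ll N^{2+\vep}\sum_{0<|a_1|\ll N^2}s(a_1)
\ll N^{2+\vep}\sum_{s\ll N}s\cdot\frac{N^2}{s^2}
\ll N^{4+\vep}.
$$
Together with Lemma \ref{lem:deg}, this gives $|\cT|\ll N^{4+\vep}$, and Theorem \ref{thm:En} follows. \qed

\end{document}
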